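\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\kk{\mathbf{k}}
\def\MM{\mathbb{M}}
\def\Sc{\mathcal{S}}
\def\Hc{\mathcal{H}}
\def\Rc{\mathcal{R}}
\def\SH{\mathbf{SH}}
\def\Hom{\mathrm{Hom}}
\def\Ker{\mathrm{Ker}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theor}{Theorem}
\numberwithin{equation}{section}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }

\title[Dieudonn\'e, Cherednik, Newton, Macdonald]{Dieudonn\'e modules, Cherednik algebras and Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Schiffmann and Vasserot \cite{SV} proved that the spherical double affine Hecke algebra of $GL(n)$ is a quotient of the double of the Hall algebra of an elliptic curve, and they extracted Macdonald polynomials from Eisenstein series. They pointed out two gaps in this picture. It has no counterpart of the affine Grassmannian, and it does not produce the polynomial representation, in which Macdonald polynomials ought to be the Hecke eigenvectors. The models which are available today use equivariant K-theory, see \cite{Va}, \cite{SV2}, \cite{BFN}, \cite{JN}. There the parameters $q,t$ are characters of an auxiliary torus, and replacing K-theory by cycles makes the algebra degenerate \cite{KN}.

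We show here that in characteristic $p$ algebraic cycles are enough. On a moduli space of Dieudonn\'e modules, Hecke correspondences act by Macdonald's operators, and the fundamental classes of the Newton strata are integral Macdonald polynomials.

\medskip

Let $\kk$ be an algebraically closed field of characteristic $p$, and let $q,t>1$ be two powers of $p$. We consider vector spaces $M$ over $\kk$ with commuting additive operators $V,F$ such that
$$V(c^qm)=cV(m),\qquad F(cm)=c^tF(m)\qquad (c\in\kk),$$
which are free of rank $n$ over the ring of power series in $V$. Let $\Sc$ be their moduli stack. Its rational Chow ring is the ring $\Lambda_n$ of symmetric polynomials in the Chern roots $z_1,\dots,z_n$ of the Hodge bundle $(M/VM)^*$. The isogenies $M\subset M'$ form stacks $\Hc_d$, where $d=\dim M'/M$, and every cycle on $\Hc_d$ defines an operator on $\Lambda_n$. Our first result is the following, see Theorem~\ref{T:Hecke}.

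\begin{theor}
These operators span exactly the positive spherical double affine Hecke algebra with parameters $(q,t)$, in its polynomial representation. The minuscule correspondences act by Macdonald's difference operators, and their joint eigenclasses are the polynomials $P_\mu(z;q,t)$.
\end{theor}

Each module $M$ has a Newton polygon $\Delta(M)\subset\RR^2_{\ge0}$, which is invariant under isogeny. A partition $\mu$ also has one, namely the convex hull $\Delta_\mu$ of the complement of its diagram in $\N^2$. We call $\lambda$ \emph{concave} if its diagram does not meet $\Delta_\lambda$, that is, if the associated monomial ideal is integrally closed. Let $\Sc_\lambda\subset\Sc$ be the locus where $\Delta(M)\subset\Delta_\lambda$. Our main result is Theorem~\ref{T:Newton}.

\begin{theor}
Let $\lambda$ be a concave partition with at most $n$ parts. Then $\Sc_\lambda$ is closed and irreducible of codimension $|\lambda|$, and
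$$[\Sc_\lambda]=(-1)^{|\lambda|}J_\lambda(z_1,\dots,z_n;q,t),$$
where $J_\lambda$ is Macdonald's integral form. The classes supported on $\Sc_\lambda$ are exactly the linear combinations of the $P_\mu(z;q,t)$ with $\Delta_\mu\subset\Delta_\lambda$.
\end{theor}

Thus every Macdonald polynomial lives on the Newton stratum cut out by its own polygon, and on no smaller one. As a consequence, the open substack where $\dim M/FM\le d$ behaves like a Grassmannian with two parameters. Its Chow ring has a basis of Macdonald polynomials indexed by the partitions in an $n\times d$ rectangle (Corollary~\ref{C:Grass}).

\medskip

For $q=t$ our objects are the Dieudonn\'e modules of equal characteristic, with uniformizer $FV$. In that classical situation, purity and the dimension of Newton strata are known, by de Jong and Oort \cite{dJO}, \cite{Oo} for $p$-divisible groups and by Viehmann \cite{Vi} for local shtukas. The closest earlier computations of classes are those of van der Geer for $p$-rank strata \cite{vdG}, of Ekedahl and van der Geer for Ekedahl--Oort strata \cite{EvdG}, and of van der Geer and Harashita for the supersingular locus \cite{vdGH}. To our knowledge the second parameter and the link with Macdonald theory are new.

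Several tools are borrowed. The use of companion matrices is Oort's \cite{Oo}. The determination of a class by its vanishing on test objects follows Feh\'er and Rim\'anyi \cite{FR}, and the ideals of symmetric functions which arise were studied by Sergeev and Veselov \cite{SeV}. The filtration argument in Section~3 is modelled on \cite{BFN}. Lattices over twisted power series are classical, and the deformed action of the affine Weyl group which they produce is the one in Elias' quantum Satake equivalence \cite{El}, \cite{ET}.

Our results have clear limits. The parameters are powers of one prime, the group is $GL(n)$, and only concave partitions are realized as fundamental classes. Above all, the construction falls short of proving that the structure constants of Macdonald polynomials are nonnegative, which is the analogue of Stanley's conjecture \cite{St}. See Section~5.2.

\medskip

Section~1 collects what we need on Macdonald polynomials. Section~2 introduces the modules and their polygons. The two theorems are proved in Sections~3 and 4, and Section~5 contains examples and consequences. Two longer arguments on Newton polygons are placed in Appendices A and B.

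The letters $q,t$ have the same meaning as in \cite{Mac}, so that our $t$ is the $v^2$ of \cite{SV}. All Chow groups have rational coefficients, and equivariant ones are those of \cite{EG}.

\section{Macdonald polynomials}

\para{1.1.} Let $\Lambda$ be the ring of symmetric functions over $\Q$, and put $\Lambda_n=\Q[z_1,\dots,z_n]^{\mathfrak S_n}$. We identify a partition $\mu$ with its diagram $\{(i,j)\in\N^2;\ i<\mu_{j+1}\}$, and write $\mu'$ for its conjugate.

We use the following facts from \cite[Chap.~VI]{Mac}. The denominators involved are products of factors $1-q^at^b$ with $(a,b)\in\N^2\setminus\{0\}$, so they do not vanish for our $q,t$. The polynomials $P_\mu=P_\mu(z;q,t)$, where $\mu$ has at most $n$ parts, form a basis of $\Lambda_n$, and the other $P_\mu$ map to zero in $\Lambda_n$. For $I\subset\{1,\dots,n\}$ let $T_I$ be the substitution $z_a\mapsto qz_a$, $a\in I$. Put
\begin{equation}\label{E:D}
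D_r[f]=\sum_{|I|=r}f(z_I)\prod_{a\in I,\,b\notin I}\frac{tz_a-z_b}{z_a-z_b}\;T_I\quad(f\in\Lambda_r),\qquad D_r=D_r[1].
\end{equation}

\begin{enumerate}
\item[(M1)] We have $D_rP_\mu=t^{-r(r-1)/2}e_r(q^{\mu_1}t^{n-1},\dots,q^{\mu_n})P_\mu$. As $q,t>1$, these eigenvalues for $r=1,\dots,n$ determine $\mu$.
\item[(M2)] If $\nu$ is obtained from $\mu$ by adding a box, then $P_\nu$ occurs in $e_1P_\mu$ with a nonzero coefficient.
\item[(M3)] We have $P_\mu(z_1,\dots,z_n)=\sum_\kappa\psi_{\mu/\kappa}\,z_n^{|\mu|-|\kappa|}P_\kappa(z_1,\dots,z_{n-1})$, where the sum is over $\mu_1\ge\kappa_1\ge\mu_2\ge\dots\ge\kappa_{n-1}\ge\mu_n$, and each $\psi_{\mu/\kappa}$ is nonzero.
\item[(M4)] The automorphism $p_r\mapsto(-1)^{r-1}\frac{1-q^r}{1-t^r}p_r$ of $\Lambda$ takes $P_\mu(q,t)$ to a nonzero multiple of $P_{\mu'}(t,q)$.
\item[(M5)] The integral form $J_\mu$ is a nonzero multiple of $P_\mu$, and
$J_\mu(1,t,\dots,t^{n-1})=\prod_{(i,j)\in\mu}(t^j-q^it^n)$.
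\end{enumerate}

Let $\SH_n\subset\mathrm{End}(\Lambda_n)$ be the algebra generated by $D_1,\dots,D_n$ and by the multiplications by elements of $\Lambda_n$. These are the operators by which the generators of the algebra $\mathbf S\ddot{\mathbf H}^{++}_n$ of \cite{SV} act in the polynomial representation. We have $[D_r[f],p_l]=(q^l-1)D_r[fp_l]$, so $\SH_n$ contains every $D_r[f]$.

\para{1.2.} For $1\le s\le n$ and $d\ge1$, let $\Lambda_n^{s,d}$ be the span of the $P_\mu\in\Lambda_n$ with $\mu_s\ge d$. Define a ring homomorphism
$$\varepsilon_d:\Lambda\to\Q[y_1,\dots,y_{d-1}],\qquad p_r\mapsto\frac{1-q^r}{t^r-1}\,p_r(y).$$

\begin{lem}\label{L:sym}
i) The image of $\Ker\varepsilon_d$ in $\Lambda_n$ is $\Lambda_n^{1,d}$. In particular $\Lambda_n^{1,d}$ is an ideal.

ii) If $f\in\Lambda_n$ belongs to $\Lambda_{n-1}^{s,d}[z_n]$, then $f\in\Lambda_n^{s+1,d}$.
\end{lem}

\begin{proof}
By (M4), $\varepsilon_d(P_\mu)$ is a nonzero multiple of $P_{\mu'}(-y;t,q)$. These polynomials vanish for $\mu_1\ge d$, and the others are linearly independent. This proves i).

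For ii) we may assume that $f=\sum a_\mu P_\mu$ is homogeneous. Suppose that $a_\mu\ne0$ for some $\mu$ with $\mu_{s+1}<d$, and choose such a $\mu$ with $\mu_1$ maximal. Put $\kappa=(\mu_2,\dots,\mu_n)$. Suppose that $a_\nu P_\nu$ contributes to the coefficient of $z_n^{\mu_1}P_\kappa$ in $f$. By (M3) we have $\nu_l\le\mu_l$ for all $l\ge2$. Hence $\nu_{s+1}<d$ and $\nu_1\ge\mu_1$, which forces $\nu=\mu$. So this coefficient is $a_\mu\psi_{\mu/\kappa}\ne0$. Since $\kappa_s<d$, this contradicts the hypothesis.
\end{proof}

\section{Dieudonn\'e modules with two parameters}

\para{2.1.} Let $R$ be the ring of series $\sum_{i\ge0}V^ic_i$ with $c_i\in\kk$, with the product
$$V^ic\cdot V^jc'=V^{i+j}c^{q^j}c'.$$
It is a complete noncommutative discrete valuation ring with maximal ideal $VR=RV$. In particular matrices over $R$ have elementary divisors. Raising the coefficients to the power $t$ is an automorphism of $R$, written $x\mapsto x^{(t)}$. We use the same notation for matrices and for Frobenius pullbacks of vector bundles.

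\para{Definition.} A \emph{Dieudonn\'e module} is a free left $R$-module $M$ of finite rank with an additive map $F:M\to M$ such that $F(xm)=x^{(t)}F(m)$ for $x\in R$. An \emph{isogeny} is an $F$-equivariant inclusion of finite colength.

\medskip

Thus $M$ is a left module over the ring $\Rc=R[F]$ in which $Fx=x^{(t)}F$. If $M$ is identified with row vectors of length $n$, then $F(m)=m^{(t)}X$ for a matrix $X$ over $R$. A change of basis replaces $X$ by $g^{(t)}Xg^{-1}$.

For $m\ge1$ put $\MM_m=\mathrm{Mat}_n(R/V^m)$ and $K_m=GL_n(R/V^m)$. The first is an affine space, whose coordinates are the entries of the matrices $X_i$ in $X=\sum V^iX_i$. The second is a smooth connected algebraic group, acting by $X\mapsto g^{(t)}Xg^{-1}$. By $\Sc$ we mean the projective system of smooth stacks $[\MM_m/K_m]$.

The subgroup $G=GL_n(\kk)$ acts linearly. Let $z_1,\dots,z_n$ be the weights of its standard representation $U=(M/VM)^*$. Then
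\begin{equation}\label{E:weights}
\text{the entry $(a,b)$ of $X_i$ has weight }\ tq^iz_a-z_b.
\end{equation}
The group $K_m$ is the semidirect product of $G$ and a split unipotent group, so $K_m$-equivariant and $G$-equivariant Chow groups agree. In particular $A^*(\Sc)=A^*_{K_m}(\MM_m)=\Lambda_n$ for every $m$.

A \emph{closed subset} $Z\subset\Sc$ is a $K_m$-stable closed subset of some $\MM_m$, identified with its preimages at higher levels. The maps $\MM_{m+1}\to\MM_m$ are $G$-equivariant vector bundles. Hence the codimension of $Z$, its class, and the ideal
$$I(Z)=\mathrm{Im}\big(A_*^G(Z)\to\Lambda_n\big)=\Ker\big(\Lambda_n\to A^*_G(\MM_m\setminus Z)\big)$$
do not depend on $m$. We write $\MM$ and $K$ when $m$ is any sufficiently large integer.

\begin{lem}\label{L:pos}
The class of an irreducible closed subset of $\Sc$ is nonzero.
\end{lem}

\begin{proof}
By \eqref{E:weights} the centre of $G$ acts on $\MM$ with the weights $tq^i-1$, which are positive. A Gr\"obner degeneration expresses the class as a nonempty sum of classes of coordinate subspaces \cite[Chap.~8]{MS}. So its value at $z=(1,\dots,1)$ is positive.
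\end{proof}

\para{2.2.} A \emph{polygon} is a set $\Delta=\mathrm{conv}(S)+\RR^2_{\ge0}$, where $S\subset\N^2$ is nonempty. It has finitely many vertices. It is determined by the numbers
$$h_{a,b}(\Delta)=\min\{ai+bj;\ (i,j)\in\Delta\},$$
where $(a,b)$ runs over the pairs of coprime positive integers. For $0\ne f\in\Rc$, let $\Delta(f)$ be the polygon generated by the exponents $(i,j)$ of the monomials $V^iF^j$ which occur in $f$.

There are no determinants over $R$, so we define the polygon of a module through another device. Fix $(a,b)$ and put
$$\Phi=F^a-V^b.$$
This additive map commutes with $V$. It induces an endomorphism of the algebraic group $M/V^mM=\mathbb G_a^{nm}$, which depends polynomially on $X\in\MM_m$. Let $\delta_m$ be the common dimension of its kernel and its cokernel, and put $e_{a,b}(M)=\sup_m\delta_m$.

\begin{prop}\label{P:polygon}
Let $M$ be a Dieudonn\'e module.
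\begin{enumerate}
\item[i)] The number $e=e_{a,b}(M)$ is finite, and $V^eM\subset\Phi M$. For $h\in\N$ we have $e\ge h$ if and only if $\delta_h\ge h$.
\item[ii)] There is a unique polygon $\Delta(M)$ with $h_{a,b}(\Delta(M))=e_{a,b}(M)$ for all $(a,b)$. It is invariant under isogeny, and $\Delta(M\oplus M')=\Delta(M)+\Delta(M')$. If $f\in\Rc$ is monic in $F$, then $\Delta(\Rc/\Rc f)=\Delta(f)$.
\item[iii)] If $ai+bj$ attains its minimum on $\Delta(M)$ at a single point, then $\Phi$ is injective on $M$.
\item[iv)] For $d\in\N$ we have $(d,0)\in\Delta(M)$ if and only if $\dim M/FM\le d$.
\end{enumerate}
\end{prop}

The proof is in Appendix A. The dimension of the kernel is upper semicontinuous in a family of homomorphisms. So by i) the condition $e_{a,b}\ge h$ defines a closed subset of $\Sc$. The next result, proved in Appendix B, is the analogue of the purity theorem of \cite{dJO}.

\begin{prop}\label{P:purity}
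Let $Y$ be an irreducible variety, and let $(M_y)_{y\in Y}$ be given by a matrix $X$ whose coefficients are regular functions on $Y$. Let $\Delta$ be a polygon containing every $\Delta(M_y)$, and let $v$ be a vertex of $\Delta$ which belongs to some $\Delta(M_y)$. Then the set $Z=\{y;\ v\notin\Delta(M_y)\}$ is closed, and each of its components has codimension one.
\end{prop}

\para{2.3.} For a partition $\mu$, let $\Delta_\mu$ be the polygon generated by $\N^2\setminus\mu$. Recall that $\lambda$ is concave if $\lambda=\N^2\setminus\Delta_\lambda$. Every $\Delta_\mu$ is the polygon of a unique concave partition. If $\lambda$ is concave, then $\Delta_\mu\subset\Delta_\lambda$ is equivalent to $\mu\supset\lambda$.

For a concave $\lambda$ with at most $n$ parts we put
$$\Sc_\lambda=\{M;\ \Delta(M)\subset\Delta_\lambda\}.$$
The polygon $\Delta_\lambda$ meets both axes, so it is cut out of $\RR^2_{\ge0}$ by finitely many inequalities $ai+bj\ge h$ with $a,b>0$. Hence $\Sc_\lambda$ is a closed subset of $\Sc$. By Proposition~\ref{P:polygon} iv),
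\begin{equation}\label{E:row}
\Sc_{(d)}=\{M;\ \dim M/FM\ge d\}.
\end{equation}

\section{The Hecke algebra}

\para{3.1.} Let $E=R^n$ be the right module of column vectors, which is dual to $M$. The quotient $E/EV^m$ is a vector space for the right action of $\kk$. The matrices $g$ and $X$ act on it linearly, and right multiplication by $V$ is $q$-semilinear.

Let $Gr_d$ be the projective variety of right submodules $E'\subset E$ of colength $d$. These varieties play the role of the affine Grassmannian. We take $m>d$, so that $U'=E'/E'V$ is a subquotient of $E/EV^m$. It is a $K$-equivariant vector bundle of rank $n$ on $Gr_d$.

We say that $E'$ is \emph{$X$-stable} if $XE'\subset E'^{(t)}$. This means that the dual lattice $M'\supset M$ is stable under $F$. Put
$$\Hc_d=\{(X,E')\in\MM\times Gr_d;\ E'\text{ is $X$-stable}\}.$$
The projection $\pi:\Hc_d\to\MM$ is proper. A class $\alpha\in A^K_*(\Hc_d)$ acts on $\Lambda_n$ by
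$$\alpha\star h=\pi_*\big(h(U')\cap\alpha\big),$$
where $h(U')$ is $h$ evaluated at the Chern roots of $U'$.

\begin{theo}\label{T:Hecke}
The operators $\alpha\,\star$, for $d\ge0$ and $\alpha\in A_*^K(\Hc_d)$, span $\SH_n$. The class of the subvariety of $\Hc_r$ defined by $EV\subset E'$ acts as $D_r$.
\end{theo}

By (M1), the joint eigenclasses of these last correspondences are the multiples of the $P_\mu$. The proof of the theorem occupies Sections 3.2 and 3.3.

\para{3.2.} For $\mathbf r=(r_1,\dots,r_s)$ with $1\le r_l\le n$, let $Y_{\mathbf r}$ be the variety of chains
$$E=E_0\supset E_1\supset\dots\supset E_s,\qquad E_{l-1}V\subset E_l,\qquad\dim E_{l-1}/E_l=r_l.$$
Put $U_l=E_l/E_lV$, $S_l=E_l/E_{l-1}V$ and $Q_l=E_{l-1}/E_l$. Multiplication by $V$ identifies $Q_l^{(q)}$ with $E_{l-1}V/E_lV$. So we have exact sequences
\begin{equation}\label{E:seq}
0\to S_l\to U_{l-1}\to Q_l\to0,\qquad0\to Q_l^{(q)}\to U_l\to S_l\to0,
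\end{equation}
and $Y_{\mathbf r}$ is a tower of Grassmann bundles. The Chern roots of $Q_l^{(q)}$ are $q$ times those of $Q_l$.

Let $\Hc_{\mathbf r}\subset\MM\times Y_{\mathbf r}$ be the subvariety where all the $E_l$ are $X$-stable. Where $E_{l-1}$ is stable, $X$ induces a map $U_{l-1}\to U_{l-1}^{(t)}$, hence a section of $\Hom(S_l,Q_l^{(t)})$. This section vanishes exactly where $E_l$ is stable. Taking the localized Euler classes \cite[\S14.1]{Fu} of these sections one after the other, we get a class $\xi_{\mathbf r}\in A^K_*(\Hc_{\mathbf r})$ of dimension $\dim\MM$.

Let $f\in\Lambda_{r_l}$ and $h\in\Lambda_n$. By \eqref{E:seq} and the usual formula for a Grassmann bundle, the integral of
$$f(Q_l)\;e\big(\Hom(S_l,Q_l^{(t)})\big)\;h(U_l)$$
along the $l$-th step of the tower is $(D_{r_l}[f]h)(U_{l-1})$. Consider now the direct image in $\Hc_d$, $d=\sum r_l$, of a class
\begin{equation}\label{E:classes}
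f_0(U)f_1(Q_1)\cdots f_s(Q_s)\cap\xi_{\mathbf r}.
\end{equation}
It acts as $f_0D_{r_1}[f_1]\cdots D_{r_s}[f_s]$, and these operators span $\SH_n$. For $\mathbf r=(r)$ the variety $\Hc_{\mathbf r}$ is a vector subbundle of $\MM\times Y_{\mathbf r}$ with quotient $\Hom(S_1,Q_1^{(t)})$, so $\xi_{\mathbf r}$ is its fundamental class. This proves the second assertion of the theorem.

\para{3.3.} It remains to see that the direct images of the classes \eqref{E:classes} span $A_*^K(\Hc_d)$.

The $K$-orbits on $Gr_d$ are the orbits $Gr^\kappa$ of the lattices $\mathrm{diag}(V^{\kappa_1},\dots,V^{\kappa_n})E$, where $\kappa$ is a partition of $d$ with at most $n$ parts. Let $\Hc^\kappa$ be the part of $\Hc_d$ over $Gr^\kappa$. On $Gr^\kappa$ we have $\dim E/(E'+EV^l)=\kappa'_1+\dots+\kappa'_l$. So the union of the $\Hc^\nu$ with $\nu\le\kappa$ in the dominance order is closed.

Take $\mathbf r=\kappa'$. A chain in $Y_{\kappa'}$ which ends at $E'\in Gr^\nu$ satisfies $E_l\supset E'+EV^l$. Hence $\nu\le\kappa$, and if $\nu=\kappa$ then $E_l=E'+EV^l$. Conversely, for $E'\in Gr^\kappa$ this formula defines a chain, whose terms are $X$-stable if $E'$ is. So $\Hc_{\kappa'}$ maps to $\bigcup_{\nu\le\kappa}\Hc^\nu$, and the map is proper and bijective over $\Hc^\kappa$. By excision and induction on $\kappa$, it is enough to show that the classes \eqref{E:classes} with $\mathbf r=\kappa'$ span $A^K_*(\Hc^\kappa)$.

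The fibre of $\Hc^\kappa$ over the diagonal lattice is the linear space
$$\MM^\kappa=\{X;\ X_{ab}\in V^{\kappa_a-\kappa_b}R\text{ for }a<b\}.$$
Its codimension is $\sum_{a<b}(\kappa_a-\kappa_b)=\sum_l\kappa'_l(n-\kappa'_l)$, which equals $\dim Y_{\kappa'}=\dim Gr^\kappa$. So $\Hc^\kappa$ is irreducible of dimension $\dim\MM$. The same holds for the partitions formed by the first $l$ columns of $\kappa$. Hence, over the open orbits, each section used to define $\xi_{\kappa'}$ vanishes in the expected codimension. Therefore $\xi_{\kappa'}$ restricts to a positive multiple of $[\Hc^\kappa]$.

Let $K^\kappa$ be the reduced stabilizer of the diagonal lattice. The map $K\times^{K^\kappa}\MM^\kappa\to\Hc^\kappa$ is finite and bijective, so $A_*^K(\Hc^\kappa)=A_*^{K^\kappa}(\MM^\kappa)$. The group $K^\kappa$ has the diagonal torus as a maximal torus, and it contains the stabilizer $\mathfrak S_\kappa$ of $\kappa$ in $\mathfrak S_n$. So $A_*^{K^\kappa}(\MM^\kappa)$ embeds in $\Q[z]^{\mathfrak S_\kappa}\cdot[\MM^\kappa]$. The Chern roots of $Q_l$ restrict to the $q^{l-1}z_a$ with $\kappa_a\ge l$. Hence the Chern classes of $U,Q_1,\dots,Q_s$ generate $\Q[z]^{\mathfrak S_\kappa}$. Theorem~\ref{T:Hecke} is proved.\qed

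\para{3.4.} The Hecke operators respect the Newton stratification.

\begin{lem}\label{L:stable}
The ideal $I(\Sc_\lambda)$ is stable under $D_1,\dots,D_n$.
\end{lem}

\begin{proof}
Suppose that $\Sc_\lambda$ is defined at level $m$. Put $\varpi=\mathrm{diag}(V,\dots,V,1,\dots,1)$, with $r$ entries equal to $V$. At level $m+1$ we have $\Hc_{(r)}=G\times^P\MM'$, where $P\subset G$ is the stabilizer of $\varpi E$ and $\MM'$ is the space of matrices $X$ for which $\varpi E$ is stable.

Conjugation $X\mapsto\varpi^{-1}X\varpi$ is polynomial in our coordinates. It defines a morphism $\MM'\to\MM_m$ and a compatible homomorphism $P\to K_m$, under which $U$ pulls back to $U'$. It replaces a module by an isogenous one, so it maps $\MM'\setminus\Sc_\lambda$ into $\MM_m\setminus\Sc_\lambda$. Thus, if $h\in I(\Sc_\lambda)$, the class $h(U')$ vanishes on $\pi^{-1}(\MM_{m+1}\setminus\Sc_\lambda)\subset\Hc_{(r)}$. Its direct image $D_rh$ then vanishes on $\MM_{m+1}\setminus\Sc_\lambda$.
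\end{proof}

\section{Classes of Newton strata}

\para{4.1.} We begin with partitions with one row.

\begin{prop}\label{P:row}
For $d\ge1$ we have $I(\Sc_{(d)})\subset\Lambda_n^{1,d}$.
\end{prop}

\begin{proof}
Let $Y=Y_{(1,\dots,1)}$ be the tower with $d$ steps, and put $w_l=c_1(Q_l)$. For a polynomial $f(w_1,\dots,w_d)$ and a series $H(w)=1+H_1w^{-1}+H_2w^{-2}+\cdots$, let $\langle f\rangle_H$ be the coefficient of $w_1^{-1}\cdots w_d^{-1}$ in
$$f(w_1,\dots,w_d)\prod_lH(w_l)\prod_{k<l}\frac{w_l-w_k}{w_l-qw_k},$$
where the fractions are expanded in powers of $w_k/w_l$. This is a polynomial in $H_1,H_2,\dots$

Let a torus act on $E$ by diagonal matrices with weights $y_1,\dots,y_n$, and on a vector space $W$ with weights $y'_1,\dots,y'_n$. By \eqref{E:seq}, the Chern roots $u$ of $U_{l-1}$ satisfy
$$\prod_u(w-u)=\prod_a(w-y_a)\prod_{k<l}\frac{w-qw_k}{w-w_k}.$$
The integral of $g(w_l)$ along the $l$-th projective bundle is the coefficient of $w^{-1}$ in $g(w)/\prod_u(w-u)$. Therefore
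\begin{equation}\label{E:int}
\int_Yf(w)\;e\big(\Hom(W,E/E_d)\big)=\langle f\rangle_H,\qquad H(w)=\prod_a\frac{w-y'_a}{w-y_a}.
\end{equation}

Now let $G$ act on $E$ through $g\mapsto g^{(t)}$, so that $\MM=\Hom(U,E/EV^m)$. The pairs $(X,E_\bullet)$ with $XE\subset E_d$ form a vector subbundle $\tilde Z$ of $\MM\times Y$, with quotient $\Hom(U,E/E_d)$. By elementary divisors, $\dim E/XE=\dim M/FM$. So by \eqref{E:row} the projection $\tilde Z\to\Sc_{(d)}$ is proper and surjective, and it is therefore surjective on rational Chow groups. The ring $A^*_G(\tilde Z)$ is generated over $\Lambda_n$ by the $w_l$. It follows from \eqref{E:int} that $I(\Sc_{(d)})$ is generated by the elements $\langle f\rangle_H$ with
$$H(w)=\prod_a\frac{w-z_a}{w-tz_a}=\exp\sum_{r\ge1}\frac{(t^r-1)p_r}{rw^r}.$$
The last expression lifts $H$, and hence $\langle f\rangle_H$, to $\Lambda$. By Lemma~\ref{L:sym} i) it is enough to prove that $\varepsilon_d$ kills $\langle f\rangle_H$.

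We have $\varepsilon_dH=\prod_{a<d}(w-qy_a)/(w-y_a)$. For $d=1$ this is $1$ and the claim is clear. Otherwise we apply \eqref{E:int} in rank $d-1$, taking for $W$ the span of the vectors $e_aV$, where the $e_a$ form the standard basis of $E$. Its weights are the $qy_a$. The space $W$ generates $EV$, which has colength $d-1$, so $W$ is contained in no $E_d$. The natural map $W\to E/E_d$ is thus an equivariant section of $\Hom(W,E/E_d)$ which vanishes nowhere. So the Euler class in \eqref{E:int} is zero.
\end{proof}

\para{4.2.} We can now prove the main theorem.

\begin{theo}\label{T:Newton}
Let $\lambda$ be a concave partition with at most $n$ parts.
\begin{enumerate}
\item[i)] The closed subset $\Sc_\lambda$ is irreducible of codimension $|\lambda|$.
\item[ii)] Its class is $(-1)^{|\lambda|}J_\lambda(z_1,\dots,z_n;q,t)$.
\item[iii)] The ideal $I(\Sc_\lambda)$ is spanned by the $P_\mu$ with $\mu\supset\lambda$.
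\end{enumerate}
\end{theo}

\begin{proof}
\emph{Step 1. The ideal $I(\Sc_\lambda)$ is contained in the span of the $P_\mu$ with $\mu\supset\lambda$.}

Fix $s$ with $d=\lambda_s\ge1$, and put $n'=n-s+1$. Consider the map $X'\mapsto X'\oplus0$ from matrices of size $n'$ to matrices of size $n$. It is equivariant for $GL_{n'}\times\mathbb G_m^{s-1}$, the torus acting trivially on the source. The module $\Rc/\Rc F$ has the polygon $(0,1)+\RR^2_{\ge0}$, so our map translates polygons by $(0,s-1)$.

If $X'\notin\Sc_{(d)}$ then the polygon of $X'\oplus0$ contains $(d-1,s-1)$. This point is a box of $\lambda$, so it is not in $\Delta_\lambda$ because $\lambda$ is concave. Hence the complement of $\Sc_{(d)}$ maps to the complement of $\Sc_\lambda$. By Proposition~\ref{P:row}, every $f\in I(\Sc_\lambda)$ belongs to $\Lambda_{n'}^{1,d}[z_{n'+1},\dots,z_n]$. Applying Lemma~\ref{L:sym} ii) $s-1$ times we get $f\in\Lambda_n^{s,d}$. This holds for each $s$, as required.

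\smallskip
\emph{Step 2. Each irreducible component $C$ of $\Sc_\lambda$ has codimension at most $|\lambda|$.}

We view a point $y\in\MM_m$ as a module $M_y$ by setting $X_i=0$ for $i\ge m$. We construct irreducible closed sets $\MM_m=Y_0\supset Y_1\supset\cdots$ containing $C$, with $Y_l$ of codimension $l$.

Let $\Delta_l$ be the convex hull of the union of the $\Delta(M_y)$, $y\in Y_l$. If $Y_l\not\subset\Sc_\lambda$, then $\Delta_l$ has a vertex $v_l$ outside $\Delta_\lambda$. It is a box of $\lambda$, and it belongs to some $\Delta(M_y)$. The set of $y\in Y_l$ with $v_l\notin\Delta(M_y)$ contains $C$. Let $Y_{l+1}$ be a component of this set which contains $C$. By Proposition~\ref{P:purity} it has codimension one in $Y_l$. As $v_l$ is an extreme point of $\Delta_l$, it does not belong to $\Delta_{l+1}$. So the $v_l$ are distinct, and the construction stops at some $l\le|\lambda|$. Then $Y_l\subset\Sc_\lambda$, so $Y_l=C$.

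\smallskip
\emph{Step 3. Proof of i) and ii).}

Let $C$ be a component of $\Sc_\lambda$. It is $K$-stable, and $[C]$ is a nonzero element of $I(\Sc_\lambda)$ by Lemma~\ref{L:pos}. By Steps 1 and 2, $C$ has codimension $|\lambda|$ and $[C]=cJ_\lambda$ for some $c\ne0$.

Let $\Sigma\subset\MM$ be the affine space of companion matrices, that is, of matrices whose row $a$ is the $(a+1)$-st standard row vector for all $a<n$. The action map $\alpha:K\times\Sigma\to\MM$ is smooth. Indeed, the map $g\mapsto g^{(t)}$ has zero differential, so the differential of $\alpha$ at $(1,X)$ is $(\gamma,\eta)\mapsto\eta-X\gamma$. The first $n-1$ rows of $X\gamma$ are the last $n-1$ rows of $\gamma$, and the last row of $\eta$ is arbitrary. Since $\alpha^{-1}(C)=K\times(C\cap\Sigma)$, the scheme $C\cap\Sigma$ is either empty or reduced of pure codimension $|\lambda|$ in $\Sigma$, and its class is the restriction of $[C]$.

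A matrix $X\in\Sigma$ defines the module $\Rc/\Rc f$ with $f=F^n-\sum_jX_{n,j+1}F^j$. Let $x_{ij}$ be the coefficient of $V^i$ in $X_{n,j+1}$. By Proposition~\ref{P:polygon} ii), $\Sc_\lambda\cap\Sigma$ is the linear subspace
$$L=\{x_{ij}=0\text{ for all }(i,j)\in\lambda\}.$$
In particular $\Sc_\lambda$ is nonempty. By \eqref{E:weights}, the one-parameter subgroup $\mathrm{diag}(u,u^t,\dots,u^{t^{n-1}})$ preserves $\Sigma$, and acts on $x_{ij}$ with weight $q^it^n-t^j$.

The restriction of $[C]$ to $\Sigma$, equivariantly for this subgroup, is $cJ_\lambda(1,t,\dots,t^{n-1})$. It is nonzero by (M5). So $C$ meets $\Sigma$, and then $C\cap\Sigma=L$. As $\alpha$ is open, $C$ is the closure of $K\cdot L$. This proves i). Finally
$$cJ_\lambda(1,t,\dots,t^{n-1})=[L]=\prod_{(i,j)\in\lambda}(q^it^n-t^j),$$
so $c=(-1)^{|\lambda|}$ by (M5). This proves ii).

\smallskip
\emph{Step 4. Proof of iii).}

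By Lemma~\ref{L:stable} and (M1), the ideal $I(\Sc_\lambda)$ is spanned by the $P_\mu$ which it contains. It contains $P_\lambda$ by ii). By (M2) it then contains $P_\mu$ for every $\mu\supset\lambda$. Step 1 gives the opposite inclusion.
\end{proof}

\section{Examples and consequences}

\para{5.1.} The following small cases can be checked by hand.

\para{Examples.} i) For $n=1$ the stratum $\Sc_{(d)}$ is given by $X_0=\dots=X_{d-1}=0$. Its class is $(t-1)(tq-1)\cdots(tq^{d-1}-1)z_1^d$.

ii) For $d=2$ and $f=1$, the proof of Proposition~\ref{P:row} produces the class
$$H_1^2+(q-1)H_2=(t-1)(qt-1)\,m_{(2)}+(t-1)^2(q+1)\,m_{(1,1)},$$
which is $J_{(2)}$.

iii) For $n=2$ the stratum $\Sc_{(1,1)}$ is the union, over the lines $\ell\subset U$, of the subspaces $\{X_0\in\Hom(U/\ell,\ell^{(t)})\}$. Localization on $\mathbb P^1$ gives the class
$$(t-1)^2z_1z_2\Big(\frac{tz_2-z_1}{z_2-z_1}+\frac{tz_1-z_2}{z_1-z_2}\Big)=(t-1)(t^2-1)z_1z_2=J_{(1,1)}.$$

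\medskip

Since $I(Z\cup Z')=I(Z)+I(Z')$, Theorem~\ref{T:Newton} iii) computes the Chow ring of the complement of any finite union of the $\Sc_\lambda$. We single out one case.

\begin{cor}\label{C:Grass}
The Chow ring of the open substack $\{\dim M/FM\le d\}$ of $\Sc$ has a basis formed by the $P_\mu(z;q,t)$ with $\mu\subset(d^n)$. If $n$ and $d$ are coprime, the classes supported on the locus where $\Delta(M)$ has the two vertices $(d,0)$, $(0,n)$ form a subspace of dimension $\frac1{n+d}\binom{n+d}n$.
\end{cor}

\begin{proof}
The open substack is the complement of $\Sc_{(d+1)}$, which gives the first assertion. On it every polygon contains $(d,0)$. Every polygon also contains $(0,n)$, see the end of Section A.3. So the locus in the second assertion is the trace of $\Sc_\lambda$, for $\lambda=\{(i,j);\ ni+dj<nd\}$. The partitions $\mu$ with $\lambda\subset\mu\subset(d^n)$ correspond to the lattice paths in the rectangle which stay above its diagonal. Their number is the rational Catalan number.
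\end{proof}

\para{5.2.} The table below compares our setting with Schubert calculus and with \cite{SV}.

\begin{center}\small
\begin{tabular}{c|c|c}
Grassmannian & Elliptic curve & Dieudonn\'e modules\\
\hline
Chow ring & automorphic functions & Chow ring\\
no parameter & eigenvalues of Frobenius & twists of $V$ and $F$\\
$s_\mu$ & Eisenstein series & Hecke eigenclass $P_\mu$\\
Schubert variety & -- & Newton stratum, of class $\pm J_\lambda$
\end{tabular}
\end{center}

\para{Remarks.} i) Theorem~\ref{T:Newton} is a degeneracy locus formula. Take a family of Dieudonn\'e modules over a smooth variety, with Hodge bundle $U$. By pullback, $P_\mu(U;q,t)$ is supported on the locus where $\Delta(M)\subset\Delta_\mu$. If this class is nonzero, then that locus is nonempty.

ii) The structure constants of the ring in Corollary~\ref{C:Grass} are Macdonald's coefficients $f^\nu_{\lambda\mu}(q,t)$. On a Grassmannian, positivity comes from moving Schubert varieties into general position. We know of no such moving lemma here, and we do not obtain the positivity of the $f^\nu_{\lambda\mu}(q,t)$.

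\appendix

\section{Proof of Proposition~\ref{P:polygon}}

In the appendices we regard algebraic groups as perfect groups \cite{Se}, so that morphisms may involve $p$-th roots. This does not affect dimensions. The $R$-linear maps between free modules are polynomial in our coordinates, and the dimension of an $R$-module of finite length is its length.

\para{A.1. Proof of i).} On $M/V^mM$ the map $F$ has zero differential, and $V$ is a shift of coordinates. So the differential of $\Phi$ has corank at most $nb$, and $\delta_m\le nb$.

The difference $\delta_{m+1}-\delta_m$ is the dimension of $(V^mM+\Phi M)/(V^{m+1}M+\Phi M)$. This group is a quotient of $V^mM/V^{m+1}M$, so it is connected. If $\delta_{m+1}=\delta_m$ it is trivial, that is, $V^mM\subset\Phi M+V^{m+1}M$. As $\Phi$ commutes with $V$ and $M$ is complete, we get $V^mM\subset\Phi M$. So the sequence $\delta_m$ increases strictly until it becomes constant, which happens at some $m\le e$. This proves i), and shows that $e=\dim M/\Phi M$.

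\para{A.2. Isogenies.} Let $M'\subset M$ be an isogeny. Then
$$\dim M/M'+e_{a,b}(M')=\dim M/\Phi M'=e_{a,b}(M)+\dim\Phi M/\Phi M'.$$
The last group is a quotient of $M/M'$, so $e_{a,b}(M')\le e_{a,b}(M)$. For large $c$ we also have an isogeny $V^cM\subset M'$, and $e_{a,b}(V^cM)=e_{a,b}(M)$. Hence $e_{a,b}(M')=e_{a,b}(M)$. The same inclusions show that $\Phi$ is injective on $M$ if it is injective on $M'$.

\para{A.3. Proof of ii) and iii).} Suppose first that $M=\Rc/\Rc f$, where $f=\sum V^iF^jc_{ij}$ is monic in $F$. Put $h=h_{a,b}(\Delta(f))$ and $B=\Rc/\Phi\Rc$. Then
$$M/\Phi M=\Rc/(\Phi\Rc+\Rc f)=B/Bf.$$
As $a,b$ are coprime, the image of $V^iF^j$ in $B$ depends only on $ai+bj$. We denote it by $\tau^{ai+bj}$. Then $B=\prod_{l\in\Gamma}\tau^l\kk$, where $\Gamma=a\N+b\N$, and
$$\tau^lc\cdot f=\sum_{i,j}\tau^{l+ai+bj}\,c^{\,q^it^{-j}}c_{ij}.$$
So multiplication by $f$ raises the order in $\tau$ by $h$, and acts on leading coefficients by
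$$\varphi(c)=\sum_{ai+bj=h}c^{\,q^it^{-j}}c_{ij}.$$
Along the line $ai+bj=h$ the exponent $q^it^{-j}$ increases strictly with $i$. Hence $\varphi:\kk\to\kk$ is surjective with finite kernel.

Let $B_l$ be the part of $B$ of order at least $l$, and take $l$ so large that $\Gamma$ contains all integers $\ge l$. By completeness $B_lf=B_{l+h}$. So $B/Bf$ is the cokernel of the map $B/B_l\to B/B_{l+h}$, which has a finite kernel. It has dimension $h$. Thus $e_{a,b}(M)=h$.

If the minimum $h$ is attained at a single point, then $\varphi$ has one term and $f$ is injective on $B$. In that case suppose that $\Phi u=u'f$ in $\Rc$. Then $u'=\Phi u''$ for some $u''$, and $u=u''f$ because $\Rc$ is a domain. So $\Phi$ is injective on $M$.

Now let $M$ be arbitrary, and let $D$ be the skew field of fractions of $R$. The ring $D[F]$ is a left and right principal ideal domain. A finitely generated torsion module over such a ring is a direct sum of cyclic modules \cite[Chap.~3]{Ja}. Applying this to $D\otimes_RM$ and multiplying the generators by a power of $V$, we get an isogeny $\bigoplus_l\Rc v_l\subset M$.

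Each $\Rc v_l$ is free over $R$, say of rank $n_l$. Modulo $V$ it is spanned by the iterates of $v_l$ under $F$, hence by the first $n_l$ of them. By Nakayama's lemma these form a basis, so $\Rc v_l=\Rc/\Rc f_l$ with $f_l$ monic of degree $n_l$. By A.2, the polygon $\Delta(M)=\sum_l\Delta(f_l)$ has the required support function, and ii) follows. Note that it contains $(0,n)$. If $ai+bj$ has a single minimum on $\Delta(M)$, then it has a single minimum on each $\Delta(f_l)$. This gives iii).

\para{A.4. Proof of iv).} Take $(a,b)=(1,d+1)$. The vertices of $\Delta(M)$ are integral, so $(d,0)\in\Delta(M)$ if and only if $e_{a,b}(M)\le d$. By i) this means that $\delta_{d+1}\le d$. Now $\delta_{d+1}$ is the length of $M/(FM+V^{d+1}M)$. By Nakayama's lemma this length is at most $d$ if and only if $\dim M/FM\le d$.\qed

\section{Proof of Proposition~\ref{P:purity}}

\para{B.1.} Choose $(a,b)$ such that $ai+bj$ attains its minimum $h$ on $\Delta$ only at $v$. Then $Z=\{y;\ e_{a,b}(M_y)>h\}$, which is a proper closed subset of $Y$.

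Suppose that $Z$ has a component of codimension at least two. Remove the other components and pass to the normalization. We may then assume that $Y$ is normal and that $Z$ is nonempty of codimension at least two. Put $Y^\circ=Y\setminus Z$.

All the $M_y$ have the same underlying module $M=R^n$. Let $y\in Y^\circ$. By Proposition~\ref{P:polygon} i) and iii), the map $\Phi_y$ is injective and its image contains $V^hM$. So $\Psi_y=\Phi_y^{-1}V^h$ is an additive endomorphism of $M$ which commutes with $V$, and
\begin{equation}\label{E:psi}
\Phi_y\Psi_y=\Psi_y\Phi_y=V^h.
\end{equation}
Put $m=2h+1$ and $A=M/V^mM$. We shall extend the maps $\Psi_y:A\to A$ across $Z$.

\para{B.2.} Put $A'=M/V^{m+h}M$, and consider the variety
$$W=\{(y,w)\in Y^\circ\times A';\ \Phi_yw\in V^hA'\}.$$
Define morphisms $\rho:W\to Y^\circ\times A$ and $\sigma:W\to A$ by
$$\rho(y,w)=(y,V^{-h}\Phi_yw),\qquad\sigma(y,w)=w\bmod V^m.$$
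Then $\rho$ is surjective and $\sigma=\Psi\circ\rho$, where $\Psi(y,u)=\Psi_y(u)$. On a fibre $W_y$ both $\rho$ and $\sigma$ are homomorphisms, so each $\Psi_y:A\to A$ is a morphism of perfect groups.

The kernel of $\Phi_y$ on $M/V^hM$ is $\Psi_yM/V^hM$. It is therefore connected, and its dimension is $\delta_h=h$. In particular
\begin{equation}\label{E:coker}
\dim A/\Psi_yA=nh-h\qquad(y\in Y^\circ).
\end{equation}
The fibre $W_y$ is the preimage of this kernel in $A'$, so it is irreducible of dimension $nm+h$. Hence a unique component $W_0$ of $W$ dominates $Y^\circ$, and it contains the general fibre. It contains the zero section, so it meets every fibre, necessarily in dimension at least $nm+h$. Thus $W=W_0$ is irreducible.

A coordinate $s$ of $\sigma$ is constant on the fibres of $\rho$. So $s^{p^c}=\rho^*g$ for some $c\ge0$ and some rational function $g$ on $Y^\circ\times A$. If $g$ had a polar divisor, then $1/g$ would be regular and zero at a general point of that divisor. This is impossible, because the point lifts to $W$, where $\rho^*g$ is regular. As $Y$ is normal and $Z$ has codimension at least two, $g$ is regular on $Y\times A$.

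So $\Psi$ extends to $Y\times A$, as a morphism followed by the extraction of $p^c$-th roots. By density each $\Psi_y$ is additive and satisfies \eqref{E:psi} on $A$. By \eqref{E:coker} and semicontinuity, $\dim A/\Psi_yA\ge nh-h$ for all $y\in Y$.

\para{B.3.} Let $y\in Z$. By \eqref{E:psi} we have, in $A$,
$$\Ker\Phi_y\subset\Ker V^h=V^{h+1}A\subset V^hA\subset\Psi_yA.$$
So $\Phi_y$ induces a bijection $A/\Psi_yA\to\Phi_yA/V^hA$. It follows that
$$nh=\dim A/V^hA=\dim A/\Phi_yA+\dim A/\Psi_yA\ge\delta_m+nh-h.$$
Hence $\delta_{h+1}\le\delta_m\le h$, and $e_{a,b}(M_y)\le h$ by Proposition~\ref{P:polygon} i). This contradicts $y\in Z$.\qed

\end{document}
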